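\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm, amssymb, amsmath, amsfonts, mathrsfs}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\les}{\lesssim}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Var}{\operatorname{Var}}

\numberwithin{equation}{section}

\title[The long time tail of a tagged particle]{The long time tail of a tagged particle in the symmetric exclusion process}
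\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the velocity autocorrelation of a tagged particle in the symmetric exclusion process on $\Z^d$ has a negative tail of exact order $t^{-d/2-1}$, at every density and in every dimension, with the amplitude given by mode coupling theory. In particular, the mean square displacement has a logarithmic correction when $d=2$. The result is deduced from a fluctuation theorem: the mean velocity given the initial configuration is, to leading order, a linear functional of that configuration, and its scaling limit is described by a homogenized heat equation with white noise as initial condition.
\end{abstract}

\maketitle

\section{Introduction}

We consider the Markov process on $\Omega=\{0,1\}^{\Z^d\setminus\{0\}}$ with generator
\begin{equation}
Lf(\eta)=\sum_{\{x,y\}}p(x-y)\big(f(\pi_{xy}\eta)-f(\eta)\big)+\sum_z p(z)(1-\eta_z)\big(f(\tau_z\eta)-f(\eta)\big).
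\label{eq:gen}
\end{equation}
Here $p$ is a symmetric jump rate of finite range, $\pi_{xy}$ exchanges $\eta_x$ and $\eta_y$, and $\tau_z$ recenters the configuration after a jump by $z$ of the particle at the origin. This is the exclusion process seen from a tagged particle, and we start it from the Bernoulli measure of density $\rho\in(0,1)$. Kipnis and Varadhan \cite{KV} proved an invariance principle for the position $X_t$ of the particle, with
\[
\E\{X_t\otimes X_t\}=2D(\rho)t+o(t).
\]
The self-diffusion matrix $D(\rho)$ is not explicit, but it is smooth in $\rho$ \cite{LOV}.

Our aim is to find the next order. It is governed by the velocity autocorrelation
\begin{equation}
Z(t)=\frac12\frac{d^2}{dt^2}\E\{X_t\otimes X_t\},\qquad t>0.
\label{eq:defZ}
\end{equation}
Since the simulations of Alder and Wainwright \cite{AW}, such correlations have been expected to decay algebraically in the presence of conservation laws. For diffusive lattice gases, the mode coupling theory of van Beijeren \cite{vB} predicts a negative tail of order $t^{-d/2-1}$, and hence a term $\log t$ in the mean square displacement when $d=2$ \cite{vBK}. See \cite{EMDB} for the analogous prediction in static media. We prove this prediction, together with the constant. The earlier results known to us are of three kinds.

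(i) For nearest neighbor jumps on $\Z$ the particles keep their order and $D=0$. The tail then follows from the work of Arratia \cite{Ar}. In the other cases there are explicit computations in limiting regimes, such as a low density of vacancies \cite{BH}. At a fixed density we know of no rigorous bound better than $Z(t)=o(t^{-1})$, which follows from \cite{KV}.

(ii) For some conservative dynamics without a tagged particle, the variance of a local function under the semigroup is known to be $ct^{-d/2}+o(t^{-d/2})$. This was proved in \cite{JLQY} for zero range processes and in \cite{GY} for non-gradient exclusion; see also \cite{GYZ}. The constant $c$ vanishes for a current, so the long time tail lies beyond this order. For the tagged particle, heat kernel upper bounds were obtained in \cite{GGM}.

(iii) For a random walk among static, independent, uniformly elliptic conductances, algebraic decay was proved in \cite{Mo}, and the upper bound $t^{-d/2-1}$ in \cite{GNO}. The latter uses estimates on the heat kernel in a fixed environment. In \eqref{eq:gen} the environment moves and reacts to the particle.

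\vskip 5mm

Our result has a parallel in the description by Gu \cite{Gu} of the fluctuations in one dimensional homogenization. There, a quenched expectation is split according to the Kipnis--Varadhan decomposition, and each part is shown to be, to first order, a linear functional of a single spatial white noise. The part that contains the corrector at the endpoint of the path solves the homogenized heat equation with a random initial condition \cite[Section 5.2]{Gu}. For the tagged particle the decomposition formally reads
\[
X_t=\text{martingale}+\phi(\eta(0))-\phi(\eta(t)),
\]
so the mean velocity given $\eta(0)$ is exactly the time derivative of that part. By reversibility, its covariance at time $t$ is $-Z(2t)$. The long time tail is therefore the variance in a fluctuation theorem of the type proved in \cite{Gu}.

The following heuristic, which is a form of the mode coupling argument, indicates what the theorem should say. Let $D_0=\frac12\sum_zp(z)z\otimes z$ be the bulk diffusion matrix. In a slowly varying density profile $\varrho$, the tagged particle is described by the generator $\nabla\cdot D(\varrho)\nabla+\varrho^{-1}\big((D(\varrho)-D_0)\nabla\varrho\big)\cdot\nabla$, see \cite{Qu,Re}. Near equilibrium its mean velocity is thus $\beta\nabla\varrho$, and relative to the particle the density spreads with the matrix $\bar D$, where
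\begin{equation}
\beta=D'(\rho)-\frac{D_0-D(\rho)}{\rho},\qquad \bar D=D_0+D(\rho).
\label{eq:beta}
\end{equation}
If $\varrho-\rho$ starts as a white noise, then $\beta\nabla\varrho(t,0)$ has a variance of order $t^{-d/2-1}$.

The proof in \cite{Gu} rests on an explicit corrector, which we do not have. Instead, we differentiate the mean velocity with respect to the initial occupation of a site. As in \cite{GNO}, the Efron--Stein inequality and Duhamel's formula then give a closed inequality for the variance. The main point is that, after a Fourier transform in the site, the whole interaction can be put into source terms that are controlled by Dirichlet forms. The spectral theorem then replaces all heat kernel estimates. The commutation identity that does this is an analogue of the pull-through formula of quantum field theory, as used in \cite{Fr}. We also use estimates graded by the degree, which go back to \cite{LY,LOV}. We include their proofs.

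\vskip 5mm

We use the following notation. The Bernoulli measure is $\mu$, expectations under $\mu$ and under the stationary process are written $\E$, and $\chi=\rho(1-\rho)$. The norm and scalar product of the complex space $L^2=L^2(\mu)$ are $\|\cdot\|$ and $\la f,g\ra=\E\{\bar fg\}$. Constants in $\les$ may depend on $p$, on $\rho$ and on a fixed local initial function. They are uniform for $\rho$ in compact subsets of $(0,1)$. We set $\la t\ra=1+t$, and write $y(t)\prec\la t\ra^{-\gamma}$ if $y(t)\les\la t\ra^{-\gamma+\delta}$ for each $\delta>0$.

Section~\ref{s:re} contains the assumptions and the results. In Section~\ref{s:err} we decompose the fluctuations and bound each part, and in Section~\ref{s:con} we pass to the limit. Section~\ref{s:dis} identifies the coefficient, completes the proofs and compares with solvable cases. Three technical lemmas are proved in Appendix~\ref{s:lem}.

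\section{Setup and main results}
\label{s:re}

Let $d\geq1$ and $\Z^d_*=\Z^d\setminus\{0\}$. We make two assumptions on $p:\Z^d\to[0,\infty)$.

(i) $p(0)=0$ and $p(z)=p(-z)$, and the support of $p$ is finite and generates $\Z^d$.

(ii) The support of $p$ has more than two points.

\begin{rem}
Assumption (ii) only excludes nearest neighbor jumps on $\Z$. That case is discussed in Section~\ref{s:solv}.
\end{rem}

The letter $z$ always denotes a point of the support of $p$. A bond is an unordered pair $\{x,y\}\subseteq\Z^d_*$ with $p(x-y)>0$. The shift in \eqref{eq:gen} is $(\tau_z\eta)_x=\eta_{\theta_zx}$, where $\theta_z$ is the permutation of $\Z^d_*$ given by
\[
\theta_zx=x+z\ \text{ for }x\neq-z,\qquad \theta_z(-z)=z.
\]
Thus $\tau_z$ preserves $\mu$ and $\tau_{-z}=\tau_z^{-1}$. Recall $\beta$ and $\bar D$ from \eqref{eq:beta}.

\begin{thm}
For every $\rho\in(0,1)$,
\begin{equation}
\lim_{t\to\infty}t^{\frac d2+1}Z(t)=-K,\qquad K=\frac{\rho(1-\rho)}{2(4\pi)^{d/2}\sqrt{\det\bar D}}\;\beta\bar D^{-1}\beta.
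\label{eq:main}
\end{equation}
Moreover $\beta\leq-D_0$ as symmetric matrices, so $K$ is positive definite.
\label{t:main}
\end{thm}

\begin{cor}
As $t\to\infty$,
\[
\E\{X_t\otimes X_t\}-2D(\rho)t=
\begin{cases}
(8K+o(1))\sqrt t, & d=1,\\
(2K+o(1))\log t, & d=2,\\
K_0-\big(\frac{8K}{d(d-2)}+o(1)\big)t^{1-\frac d2}, & d\geq3,
\end{cases}
\]
where $K_0=-2\int_0^\infty sZ(s)ds$.
\label{c:msd}
\end{cor}

Let $P_t=e^{tL}$, and let
\[
b(\eta)=\sum_zp(z)z(1-\eta_z)=-\sum_zp(z)z(\eta_z-\rho)
\]
be the local drift. Then $P_tb(\eta)$ is the mean velocity at time $t$ given the initial configuration $\eta$. Denote by $q_t$ the heat kernel of $\partial_t-\nabla\cdot\bar D\nabla$ on $\R^d$. Theorem~\ref{t:main} follows from the first part of the next result.

\begin{thm}
As $t\to\infty$, the following expansions hold with errors measured in $L^2$.

(i) The mean velocity satisfies
\[
P_tb=-\beta\sum_{x\in\Z^d_*}\nabla q_t(x)(\eta_x-\rho)+o(t^{-\frac d4-\frac12}).
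\]
In particular, as $\eps\to0$, the process $(\eps^{-d/2-1}P_{t/\eps^2}b)_{t>0}$ converges in finite dimensional distributions to $(\beta\nabla u(t,0))_{t>0}$, where
\[
\partial_tu=\nabla\cdot\bar D\nabla u,\qquad u(0,\cdot)=\sqrt\chi\,\dot\W,
\]
and $\dot\W$ is a spatial white noise.

(ii) For every local function $f$, with $\bar f(\rho)=\E\{f\}$,
\[
P_tf=\bar f(\rho)+\bar f'(\rho)\sum_{x\in\Z^d_*}q_t(x)(\eta_x-\rho)+o(t^{-\frac d4}).
\]
\label{t:fluct}
\end{thm}

\subsection{The environment seen from the particle}

Set $\nabla_{xy}f=f\circ\pi_{xy}-f$ and $\nabla_zf=f\circ\tau_z-f$. The adjoint of $\nabla_z$ is $\nabla_{-z}$. Write $L=L_0+L_1$ for the two sums in \eqref{eq:gen}. We use the following standard facts, see \cite{KV} and \cite[Chapter 6]{KLO}. The process is reversible with respect to $\mu$, the local functions form a core for $L$ in $L^2$, and the Dirichlet form is
\begin{align*}
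\cE(f)&=\cE_0(f)+\frac12\sum_zp(z)\E\{(1-\eta_z)|\nabla_zf|^2\},\\
\cE_0(f)&=\frac12\sum_{\{x,y\}}p(x-y)\|\nabla_{xy}f\|^2.
\end{align*}
Let $\partial_xf=f|_{\eta_x=1}-f|_{\eta_x=0}$. Since $\eta_z\circ\tau_{-z}=\eta_{-z}$, we have
\begin{equation}
\frac12\sum_zp(z)z\,\E\{(1-\eta_z)\nabla_zf\}=-\E\{bf\}=\chi\sum_zp(z)z\,\E\{\partial_zf\}.
\label{eq:b}
\end{equation}

The process $X_t-\int_0^tb(\eta(s))ds$ is a martingale with covariance $2(1-\rho)D_0t$. Under time reversal $X_t$ changes sign and the integral does not, so the two are uncorrelated \cite{DFGW}. Hence
\begin{equation}
\E\{X_t\otimes X_t\}=2(1-\rho)D_0t-2\int_0^t(t-s)C(s)ds,
\label{eq:msd}
\end{equation}
where
\begin{equation}
C(t)=\E\{P_tb\otimes b\}=\E\{P_{t/2}b\otimes P_{t/2}b\}=-Z(t).
\label{eq:C}
\end{equation}
By \eqref{eq:b}, $|\E\{bf\}|\les\cE(f)^{1/2}$. So $C$ is integrable, and
\begin{equation}
D=(1-\rho)D_0-\Gamma,\qquad \Gamma=\int_0^\infty C(t)dt\geq0.
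\label{eq:GK}
\end{equation}
The spectral theorem gives $\xi\cdot\Gamma\xi=\sup_f\big(2\E\{f\,\xi\cdot b\}-\cE(f)\big)$, with $f$ real and local. Together with \eqref{eq:b}, this is the usual variational formula
\begin{equation}
\xi\cdot D\xi=\inf_f\Big(\cE_0(f)+\frac12\sum_zp(z)\E\{(1-\eta_z)(\xi\cdot z+\nabla_zf)^2\}\Big).
\label{eq:var}
\end{equation}

\subsection{An orthogonal expansion}

The functions $\Phi_A=\prod_{x\in A}(\eta_x-\rho)/\sqrt\chi$, for finite $A\subseteq\Z^d_*$, form an orthonormal basis of $L^2$. We write $f=\sum_A\hat f(A)\Phi_A$ and define
\[
N\Phi_A=|A|\Phi_A,\qquad \Lambda=(N+1)^{1/2},\qquad \ell\Phi_A=\Big(1+\sum_{x\in A}|x|\Big)\Phi_A.
\]
The operators $\nabla_{xy}$ and $\nabla_z$ commute with the degree $N$. The operator $\partial_z$ and the multiplication by $\eta_z$ are bounded and change the degree by at most one, so they are also bounded for the norm $\|\Lambda\cdot\|$. Moreover
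\[
\chi\sum_x\|\partial_xf\|^2=\|N^{1/2}f\|^2,\qquad \cE_0(f)\les\|N^{1/2}f\|^2.
\]

Let $\cS$ be the space of $f$ with $\|\ell^mf\|<\infty$ for all $m$, with the topology given by these norms. Local functions are dense in $\cS$. For $k\in\T^d=[-\pi,\pi]^d$, set
\[
a_kf=\sum_{x\in\Z^d_*}e^{ik\cdot x}\partial_xf.
\]
By Lemma~\ref{lem:reg}, $L$ and $a_k$ are continuous on $\cS$, and $t\mapsto P_tf$ is continuously differentiable in $\cS$ for local $f$. This justifies the computations below.

For $g:\T^d\to L^2$, let $\|g\|_*^2=(2\pi)^{-d}\int_{\T^d}\|g(k)\|^2dk$. By Plancherel's identity, the Efron--Stein inequality takes the form
\begin{equation}
\Var(f)\leq\|N^{1/2}f\|^2=\chi\|a_kf\|_*^2.
\label{eq:ES}
\end{equation}

\section{Error decomposition and decay estimates}
\label{s:err}

In view of \eqref{eq:ES}, we look for an equation satisfied by $a_kP_tf$. Define
\[
\nabla^k_zg=e^{ik\cdot z}g\circ\tau_z-g,\qquad H_k=-L_0-\sum_zp(z)(1-\eta_z)\nabla_z^k.
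\]
The operator $H_k$ is a bounded self-adjoint perturbation of $-L_0$, with quadratic form
\begin{equation}
\cE^k(g)=\cE_0(g)+\frac12\sum_zp(z)\E\{(1-\eta_z)|\nabla^k_zg|^2\}\geq\cE_0(g).
\label{eq:formk}
\end{equation}
Let $\omega(k)=\sum_zp(z)(1-\cos k\cdot z)$. It is comparable to $|k|^2$ on $\T^d$, and $\omega(k)=k\cdot D_0k+O(|k|^4)$. We also set
\begin{align*}
J_zf&=\nabla_zf-\eta_z\partial_z\nabla_zf=(\nabla_zf)|_{\eta_z=0},\\
U_zf&=\tfrac12\big(J_zf+(1-\eta_z)\partial_z\nabla_zf\big),\\
Q_zf&=(2-\eta_z)\partial_zf.
\end{align*}

\begin{prop}
For $f\in\cS$,
\begin{equation}
a_kLf=-(H_k+\omega(k))a_kf+R^1_kf+R^2_kf,
\label{eq:pull}
\end{equation}
where
\begin{align*}
R^1_kf={}&\sum_zp(z)\Big(\nabla_{-z}U_zf-(e^{ik\cdot z}-1)J_zf-\frac i2\sin(k\cdot z)(2-\eta_z)\partial_z\nabla_zf\Big),\\
R^2_kf={}&\sum_zp(z)\Big((\cos(k\cdot z)-1)Q_zf+\frac i2\sin(k\cdot z)\nabla_zQ_{-z}f\Big)+G_kf,\\
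G_kf={}&2\sum_{\{x,y\}}p(x-y)(e^{ik\cdot x}-e^{ik\cdot y})(\eta_y-\eta_x)\partial_x\partial_yf.
\end{align*}
\label{p:pull}
\end{prop}

\begin{proof}
We may assume that $f$ is local. We start with $L_0$. We have $\partial_x(f\circ\pi_{xy})=(\partial_yf)\circ\pi_{xy}$, and the derivatives at sites other than $x,y$ commute with $\pi_{xy}$. Hence
\[
a_k\nabla_{xy}f-\nabla_{xy}a_kf=(e^{ik\cdot x}-e^{ik\cdot y})(\partial_yf-\partial_xf)\circ\pi_{xy}.
\]
Since $f$ is affine in each variable,
\[
(\partial_yf-\partial_xf)\circ\pi_{xy}=\partial_yf-\partial_xf+2(\eta_y-\eta_x)\partial_x\partial_yf.
\]
We sum over the bonds. The coefficient of $\partial_xf$ is
\[
\sum_{y\neq0}p(x-y)(e^{ik\cdot y}-e^{ik\cdot x})=-\omega(k)e^{ik\cdot x}+p(x)(e^{ik\cdot x}-1),
\]
so
\begin{equation}
a_kL_0f=(L_0-\omega(k))a_kf+\sum_zp(z)(e^{ik\cdot z}-1)\partial_zf+G_kf.
\label{eq:L0}
\end{equation}

For $L_1$ we use $\partial_x(f\circ\tau_z)=(\partial_{\theta_{-z}x}f)\circ\tau_z$. In particular,
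\begin{equation}
\partial_z\nabla_zf=(\partial_{-z}f)\circ\tau_z-\partial_zf.
\label{eq:dz}
\end{equation}
The derivative of $(1-\eta_z)\nabla_zf$ at $x\neq z$ is $(1-\eta_z)\big((\partial_{x-z}f)\circ\tau_z-\partial_xf\big)$, and at $x=z$ it is $-J_zf$. Therefore
\begin{align*}
&a_k\big((1-\eta_z)\nabla_zf\big)-(1-\eta_z)\nabla^k_za_kf\\
&\qquad=(1-\eta_z)\big(e^{ik\cdot z}\partial_zf-(\partial_{-z}f)\circ\tau_z\big)-e^{ik\cdot z}J_zf\\
&\qquad=(e^{ik\cdot z}-1)\big((1-\eta_z)\partial_zf-J_zf\big)-2U_zf.
\end{align*}
Together with \eqref{eq:L0}, this gives
\[
a_kLf+(H_k+\omega(k))a_kf=\sum_zp(z)\Big((e^{ik\cdot z}-1)(Q_zf-J_zf)-2U_zf\Big)+G_kf.
\]

It remains to pair $z$ with $-z$. We have $(\nabla_zf)\circ\tau_{-z}=-\nabla_{-z}f$, and composition with $\tau_{-z}$ turns the variable $\eta_z$ into $\eta_{-z}$. So $(U_zf)\circ\tau_{-z}=-U_{-z}f$, and
\[
-2\sum_zp(z)U_zf=\sum_zp(z)\nabla_{-z}U_zf.
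\]
Next, $\sum_zp(z)\sin(k\cdot z)Q_zf=\frac12\sum_zp(z)\sin(k\cdot z)(Q_zf-Q_{-z}f)$, and by \eqref{eq:dz},
\[
Q_zf-Q_{-z}f=\nabla_zQ_{-z}f-(2-\eta_z)\partial_z\nabla_zf.
\]
Substituting these identities, we obtain \eqref{eq:pull}.
\end{proof}

Let $f$ be a real local function of mean zero. Put $F_t=P_tf$ and
\[
S_k(t)=e^{-t(H_k+\omega(k))}.
\]
Duhamel's formula gives the decomposition
\begin{equation}
a_kF_t=v_0(t,k)+v_1(t,k)+v_2(t,k),
\label{eq:dec}
\end{equation}
with
\[
v_0(t,k)=S_k(t)a_kf,\qquad v_j(t,k)=\int_0^tS_k(t-s)R^j_kF_s\,ds,\quad j=1,2.
\]
The next two lemmas control the integrals. The first bounds the sources in terms of
\[
[g]_1=\cE_0(Ng)^{1/2},\qquad [g]_2=\big(\|Ng\|\,[g]_1\big)^{1/2},
\]
and the second will allow us to remove the factors $N$.

\begin{lem}
For $g\in\cS$, $k\in\T^d$, $t>0$ and $j=1,2$,
\[
\|S_k(t)R^j_kg\|\les t^{-\frac12}e^{-t\omega(k)/2}|k|^{j-1}[g]_j.
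\]
\label{lem:source}
\end{lem}

\begin{lem}
For every integer $n\geq1$, $\sup_{t\geq0}\|N^nF_t\|\les1$.
\label{lem:degree}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:source}]
By Lemma~\ref{lem:shift}, applied in each degree,
\begin{equation}
|\la\nabla_zh,u\ra|\les\cE_0(h)^{1/2}\|\Lambda u\|,\qquad \|\Lambda\nabla_zg\|\les[g]_1.
\label{eq:dual}
\end{equation}
The second bound implies $\|\Lambda U_zg\|+\|J_zg\|+\|\partial_z\nabla_zg\|\les[g]_1$. Hence
\[
|\la h,R^1_kg\ra|\les\big(\cE_0(h)^{1/2}+|k|\|h\|\big)[g]_1.
\]

By Lemma~\ref{lem:trace}, $\|\Lambda Q_zg\|\les[g]_2$. The summand of $G_kg$ indexed by $\{x,y\}$ changes sign under $\pi_{xy}$. In its scalar product with $h$ we may thus replace $h$ by $-\frac12\nabla_{xy}h$. The Cauchy--Schwarz inequality and Lemma~\ref{lem:trace} then give $|\la h,G_kg\ra|\les|k|\cE_0(h)^{1/2}[g]_2$. Using \eqref{eq:dual} for the term $\nabla_zQ_{-z}g$, we find
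\[
|\la h,R^2_kg\ra|\les\big(\cE_0(h)^{1/2}+|k|\|h\|\big)|k|[g]_2.
\]

Now take $h=S_k(t)h_0$ with $\|h_0\|=1$. By \eqref{eq:formk} and the spectral theorem,
\[
\cE_0(h)+|k|^2\|h\|^2\les\la h,(H_k+\omega(k))h\ra\leq\sup_{\lambda\geq\omega(k)}\lambda e^{-2t\lambda}\leq t^{-1}e^{-t\omega(k)}.
\]
The lemma follows by duality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:degree}]
Let $w=(N+n_0)^n$, with $n_0\geq1$ to be chosen, and let $h=wF_t$. Since $w$ commutes with all the gradients,
\[
\frac12\frac d{dt}\|h\|^2=-\cE_0(h)-\frac12\sum_zp(z)\la\nabla_zh,w(1-\eta_z)w^{-1}\nabla_zh\ra.
\]
For $z\notin A$, the multiplication by $1-\eta_z$ acts on the span of $\Phi_A$ and $\Phi_{A\cup\{z\}}$ as a nonnegative symmetric matrix with off-diagonal entry $-\sqrt\chi$. Conjugating by $w$ and taking the symmetric part multiplies this entry by
\[
\frac{r+r^{-1}}2=1+\frac{(r-1)^2}{2r},\qquad r=\Big(1+\frac1{|A|+n_0}\Big)^n.
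\]
Since $r-1\leq2^n(|A|+n_0)^{-1}$, Lemma~\ref{lem:shift} yields
\[
-\la\nabla_zh,w(1-\eta_z)w^{-1}\nabla_zh\ra\leq C_n\|(N+n_0)^{-1}\nabla_zh\|^2\leq\frac{C_n'}{n_0}\cE_0(h),
\]
with constants independent of $n_0$. For large $n_0$ the norm $\|wF_t\|$ is therefore nonincreasing. It is finite at $t=0$ because $f$ is local.
\end{proof}

We can now close the estimate. From here on we write
\[
\alpha=\frac d4+\frac12\geq\frac34.
\]

\begin{prop}
Let $\gamma=\alpha$ if $f$ is a component of $b$, and $\gamma=d/4$ for a general local $f$ of mean zero. Then
\begin{equation}
\|F_t\|\prec\la t\ra^{-\gamma},\qquad \cE(F_t)^{1/2}+[F_t]_1\prec\la t\ra^{-\gamma-\frac12},
\label{eq:decay}
\end{equation}
and
\begin{equation}
\|v_1(t,\cdot)\|_*\prec\la t\ra^{-\min(\alpha,\gamma+\frac14)},\qquad \|v_2(t,\cdot)\|_*\prec\la t\ra^{-\gamma-\frac14}.
\label{eq:v12}
\end{equation}
\label{p:decay}
\end{prop}

\begin{proof}
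We have $\|v_0(t,k)\|\leq e^{-t\omega(k)}\|a_kf\|$. In general $\|a_kf\|\les1$, while
\begin{equation}
a_kb=-\sum_zp(z)ze^{ik\cdot z}=-2iD_0k+O(|k|^3).
\label{eq:akb}
\end{equation}
In both cases $\|v_0(t,\cdot)\|_*\les\la t\ra^{-\gamma}$.

Suppose that $\|F_t\|\prec\la t\ra^{-\nu}$ for some $\nu\in[0,\gamma]$. This is true for $\nu=0$. The spectral theorem gives
\[
\cE(F_t)\leq\min\big(\cE(f),\,t^{-1}\|F_{t/2}\|^2\big)\prec\la t\ra^{-2\nu-1}.
\]
By H\"older's inequality in the degree,
\[
\|NF_t\|\leq\|F_t\|^{1-\frac1n}\|N^nF_t\|^{\frac1n},\qquad \cE_0(NF_t)\leq\cE_0(F_t)^{1-\frac1n}\cE_0(N^nF_t)^{\frac1n}.
\]
The last factors are bounded by Lemma~\ref{lem:degree}, and $n$ is arbitrary. Hence
\[
[F_t]_1\prec\la t\ra^{-\nu-\frac12},\qquad [F_t]_2\prec\la t\ra^{-\nu-\frac14}.
\]

Integrating the bound of Lemma~\ref{lem:source} in $k$, we get
\begin{equation}
\|S_k(t)R^j_kg\|_*\les t^{-\frac12}\la t\ra^{-\frac d4-\frac{j-1}2}[g]_j.
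\label{eq:kernel}
\end{equation}
For $a\geq\frac12$ and $a'\geq0$, splitting the integral at $t/2$ shows that
\[
\int_0^t(t-s)^{-\frac12}\la t-s\ra^{\frac12-a}\la s\ra^{-a'}ds\prec\la t\ra^{-\min(a,\,a',\,a+a'-1)}.
\]
We use $(a,a')=(\alpha,\nu+\frac12)$ for $v_1$, and $(a,a')=(\alpha+\frac12,\nu+\frac14)$ for $v_2$. Since $\alpha\geq\frac34$ and $\nu\leq\alpha$, this gives \eqref{eq:v12} with $\nu$ in place of $\gamma$. By \eqref{eq:ES} and \eqref{eq:dec},
\[
\|F_t\|\prec\la t\ra^{-\min(\gamma,\nu+\frac14)}.
\]
After finitely many steps we reach $\nu=\gamma$, and the bounds above are then the claimed ones.
\end{proof}

\section{Convergence of the rescaled fluctuations}
\label{s:con}

For $f=b$, Proposition~\ref{p:decay} shows that $v_2$ is negligible and that the source of $v_1$ is integrable in time. The small loss in \eqref{eq:decay} concerns only the time $s$ of the source, and not the time $t-s$ during which it is propagated. We can therefore fix $s$ and let $t\to\infty$. For this, a qualitative homogenization result is enough. In this section
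\[
t=\eps^{-2},\qquad k=\eps\kappa,
\]
and operators act on vector valued functions componentwise.

\subsection{The corrector and the homogenization of $H_k$}

If $g\in L^2$ and $\cE_0(g)=0$, then $\hat g(\theta_zA)=\hat g(A)$ by Lemma~\ref{lem:shift}. A nonempty finite set has an infinite orbit under $\theta_z$, so $g$ is constant. Let $\sH$ be the completion of the domain of $\cE$, modulo constants, for the norm $\cE^{1/2}$. Local functions are dense in $\sH$. The operators $(1-\eta_z)\nabla_z$ and, by \eqref{eq:dual}, $\Lambda^{-1}\nabla_z$ extend to bounded maps from $\sH$ to $L^2$.

By \eqref{eq:decay} and \eqref{eq:dual},
\begin{equation}
\cE(P_sb)^{1/2}+[P_sb]_1+\|\nabla_zP_sb\|+\|U_zP_sb\|\les\la s\ra^{-\frac98}.
\label{eq:int}
\end{equation}
We can thus define the corrector and two associated functions by
\[
\phi=\int_0^\infty P_sb\,ds,\qquad \nabla_z\phi=\int_0^\infty\nabla_zP_sb\,ds,\qquad U_z\phi=\int_0^\infty U_zP_sb\,ds.
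\]
The first integral converges in $\sH$, and the other two in $L^2$. For local $h$ we have $\int_0^T\cE(h,P_sb)ds=\la h,b-P_Tb\ra$, so $\cE(h,\phi)=\la h,b\ra$. By \eqref{eq:b} and \eqref{eq:GK},
\begin{equation}
\frac12\sum_zp(z)z\otimes\E\{(1-\eta_z)(z+\nabla_z\phi)\}=D.
\label{eq:flux}
\end{equation}

\begin{lem}
Fix $\kappa\in\R^d$ and functions $u_z$ with $\|\Lambda u_z\|<\infty$. Suppose that $r_\eps\to r$ in $L^2$ and $s_\eps\to1$ as $\eps\to0$. Set
\[
y_\eps=r_\eps+\frac1\eps\sum_zp(z)\nabla_{-z}u_z,\qquad c=\E\{r\}-i\sum_zp(z)\E\{u_z\,\kappa\cdot\nabla_z\phi\}.
\]
Then $S_{\eps\kappa}(s_\eps/\eps^2)y_\eps$ converges in $L^2$ to the constant $ce^{-\kappa\cdot\bar D\kappa}$.
\label{lem:hom}
\end{lem}

\begin{proof}
We work along an arbitrary sequence $\eps\to0$. Let
\[
T_\eps=(1+\eps^{-2}H_{\eps\kappa})^{-1},\qquad m=(1+\kappa\cdot D\kappa)^{-1}.
\]
We first show that
\begin{equation}
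T_\eps y_\eps\to mc\quad\text{in }L^2.
\label{eq:res}
\end{equation}

Let $g_\eps\to g$ weakly in $L^2$, and put $w_\eps=T_\eps g_\eps$. For $h$ in the domain of $\cE$,
\begin{equation}
\la h,w_\eps\ra+\eps^{-2}\cE^{\eps\kappa}(h,w_\eps)=\la h,g_\eps\ra.
\label{eq:weak}
\end{equation}
The choice $h=w_\eps$ shows that $\|w_\eps\|$ and $\eps^{-2}\cE^{\eps\kappa}(w_\eps)$ are bounded. Since
\[
\nabla^{\eps\kappa}_zw_\eps=(e^{i\eps\kappa\cdot z}-1)w_\eps\circ\tau_z+\nabla_zw_\eps,
\]
$\cE(w_\eps/\eps)$ is bounded too. Along a subsequence, $w_\eps\to w$ weakly in $L^2$ and $w_\eps/\eps\to\psi$ weakly in $\sH$. By lower semicontinuity $\cE_0(w)=0$, so $w$ is a constant. Moreover
\[
\eps^{-1}(1-\eta_z)\nabla_z^{\eps\kappa}w_\eps\to(1-\eta_z)(iw\,\kappa\cdot z+\nabla_z\psi)\quad\text{weakly in }L^2.
\]

Take $h$ local in \eqref{eq:weak}, multiply by $\eps$, and pass to the limit. By \eqref{eq:b} we obtain $\cE(h,\psi)=iw\la h,\kappa\cdot b\ra$, that is, $\psi=iw\,\kappa\cdot\phi$. Next take $h=1$. By \eqref{eq:flux}, the limit is $(1+\kappa\cdot D\kappa)w=\E\{g\}$. Thus $w=m\E\{g\}$, and the whole sequence converges. It follows that
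\begin{align*}
\la g_\eps,T_\eps y_\eps\ra&=\la w_\eps,r_\eps\ra+\sum_zp(z)\la\Lambda^{-1}\nabla_z(w_\eps/\eps),\Lambda u_z\ra\\
&\to\bar wc=\la g,mc\ra.
\end{align*}
With $g_\eps=g$, this says that $T_\eps y_\eps\to mc$ weakly. We may then take $g_\eps=T_\eps y_\eps$, which gives the convergence of the norms. This proves \eqref{eq:res}.

The case $u_z=0$ of \eqref{eq:res} shows that $T_\eps\to m\E$ strongly. These operators are self-adjoint with spectrum in $[0,1]$. Let $e_s(x)=x^{-1}e^{s-s/x}$ for $x\in(0,1]$, and $e_s(0)=0$. The function $e_1$ is continuous on $[0,1]$, and $e_{s_\eps}\to e_1$ uniformly. By polynomial approximation, $e_{s_\eps}(T_\eps)\to e_1(m\E)$ strongly. Therefore
\[
e^{-s_\eps\eps^{-2}H_{\eps\kappa}}y_\eps=e_{s_\eps}(T_\eps)T_\eps y_\eps\to e_1(m)mc=ce^{-\kappa\cdot D\kappa}.
\]
Since $\eps^{-2}\omega(\eps\kappa)\to\kappa\cdot D_0\kappa$, the lemma follows.
\end{proof}

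Below, functions of $\kappa$ are extended by zero outside $\eps^{-1}\T^d$, and $c_0$ denotes a positive constant.

\subsection{Analysis of $v_0$}

Let $f$ be local with mean zero. Then $a_{\eps\kappa}f\to a_0f$ in $L^2$, and $\E\{a_0f\}=\bar f'(\rho)$. Also $\|v_0(t,\eps\kappa)\|\les e^{-c_0|\kappa|^2}$. By Lemma~\ref{lem:hom} with $u_z=0$ and dominated convergence,
\[
v_0(t,\eps\kappa)\to\bar f'(\rho)e^{-\kappa\cdot\bar D\kappa}\quad\text{in }L^2(\R^d\times\Omega).
\]
We return to the variable $k$ and use \eqref{eq:v12} with $\gamma=d/4$. This gives
\begin{equation}
\big\|a_kP_tf-\bar f'(\rho)e^{-tk\cdot\bar Dk}\big\|_*=o(t^{-\frac d4}).
\label{eq:conf}
\end{equation}

For $f=b$ we take $r_\eps=\eps^{-1}a_{\eps\kappa}b$ and use \eqref{eq:akb}. The dominating function is now a multiple of $|\kappa|e^{-c_0|\kappa|^2}$, and
\begin{equation}
\eps^{-1}v_0(t,\eps\kappa)\to-2iD_0\kappa\,e^{-\kappa\cdot\bar D\kappa}\quad\text{in }L^2(\R^d\times\Omega).
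\label{eq:conv0}
\end{equation}

\subsection{Analysis of $v_1$}

Let $F_s=P_sb$. By \eqref{eq:kernel} and \eqref{eq:decay}, the times $s\in[t/2,t]$ contribute to $\|v_1(t,\cdot)\|_*$ at most a constant times
\[
\sup_{s\geq t/2}[F_s]_1\int_0^{t}s^{-\frac12}\la s\ra^{-\frac d4}ds\prec\la t\ra^{-\alpha-\frac14}.
\]
This is $o(t^{-\alpha})$, and $t^{-\alpha}=\eps^{1+d/2}$. So these times do not contribute to the limit of $\eps^{-1}v_1(t,\eps\kappa)$ in $L^2(\R^d\times\Omega)$. For $s\leq t/2$, Lemma~\ref{lem:source} and \eqref{eq:int} give
\begin{equation}
\eps^{-1}\|S_{\eps\kappa}(t-s)R^1_{\eps\kappa}F_s\|\les e^{-c_0|\kappa|^2}\la s\ra^{-\frac98}.
\label{eq:dom}
\end{equation}

Fix $s$ and $\kappa$. The function $\eps^{-1}R^1_{\eps\kappa}F_s$ has the form of $y_\eps$ in Lemma~\ref{lem:hom}, with
\[
u_z=U_zF_s,\qquad r=-i\sum_zp(z)(\kappa\cdot z)\Big(J_zF_s+\frac12(2-\eta_z)\partial_z\nabla_zF_s\Big).
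\]
We compute $\E\{r\}$. The function $\nabla_zF_s$ has mean zero, and $\partial_z\nabla_zF_s$ does not depend on $\eta_z$. By \eqref{eq:dz}, the mean of the last bracket is thus
\[
\Big(1-\frac{3\rho}2\Big)\E\{\partial_z\nabla_zF_s\}=\Big(1-\frac{3\rho}2\Big)\E\{\partial_{-z}F_s-\partial_zF_s\}.
\]
By \eqref{eq:b} and \eqref{eq:C}, we get $\E\{r\}=-i(2-3\rho)\chi^{-1}C(s)\kappa$.

We apply Lemma~\ref{lem:hom} with $s_\eps=1-\eps^2s$, and integrate in $s$ and $\kappa$ using \eqref{eq:dom}. With
\[
\Theta=\sum_zp(z)\E\{U_z\phi\otimes\nabla_z\phi\},
\]
the result is
\begin{equation}
\eps^{-1}v_1(t,\eps\kappa)\to-i\Big(\frac{2-3\rho}\chi\Gamma+\Theta\Big)\kappa\,e^{-\kappa\cdot\bar D\kappa}\quad\text{in }L^2(\R^d\times\Omega).
\label{eq:conv1}
\end{equation}

Adding \eqref{eq:conv0} and \eqref{eq:conv1}, and using \eqref{eq:v12} for $v_2$, we conclude that
\begin{equation}
\big\|a_kP_tb-i\beta_*k\,e^{-tk\cdot\bar Dk}\big\|_*=o(t^{-\alpha}),\qquad \beta_*=-2D_0-\frac{2-3\rho}\chi\Gamma-\Theta.
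\label{eq:conb}
\end{equation}

\section{Discussion}
\label{s:dis}

\subsection{The mode coupling coefficient}

The matrix $\Theta$ is quadratic in the corrector. It can be expressed through $D$ because $a_0$ differentiates expectations with respect to the density.

\begin{prop}
The matrix $D$ is differentiable on $(0,1)$, and $\beta_*=\beta\leq-D_0$.
\label{p:beta}
\end{prop}

\begin{proof}
The function $F_t=P_tb$ on $\Omega$ does not depend on $\rho$. By Lemma~\ref{lem:reg} it is continuous, and $\sum_x\|\partial_xF_t\|_\infty<\infty$. The same then holds for $\partial_zF_t$. Any function $g$ with these two properties satisfies $\frac d{d\rho}\E\{g\}=\E\{a_0g\}$. Indeed, this is clear for local functions, and if $g_n(\eta)=g(\eta1_{[-n,n]^d})$, then $g_n\to g$ and $a_0g_n\to a_0g$ uniformly.

By \eqref{eq:b}, $C(t)/\chi=-\sum_zp(z)\E\{\partial_zF_t\}\otimes z$. Since $a_0$ and $\partial_z$ commute, a second use of \eqref{eq:b} gives
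\[
\chi\frac d{d\rho}\frac{C(t)}\chi=\E\{a_0F_t\otimes b\}.
\]
Now take $k=0$ in \eqref{eq:dec}. We have $a_0b=0$, $R^2_0=0$ and $S_0(t)=P_t$, so
\[
\E\{a_0F_t\otimes b\}=\sum_zp(z)\int_0^t\E\{U_zF_s\otimes\nabla_zF_{t-s}\}ds.
\]
By \eqref{eq:int} this is $O(\la t\ra^{-9/8})$, locally uniformly in $\rho$. We may therefore differentiate $\Gamma/\chi$ under the integral sign, and we find
\[
\Theta=\chi\frac d{d\rho}\frac\Gamma\chi=\Gamma'-\frac{1-2\rho}\chi\Gamma.
\]
Inserting this in \eqref{eq:conb} and using $\Gamma=(1-\rho)D_0-D$, we obtain
\[
\beta_*=-2D_0-\frac\Gamma\rho-\Gamma'=D'-\frac{D_0-D}\rho=\beta.
\]

By \eqref{eq:GK}, $(D_0-D)/\rho\geq D_0$. It remains to show that $D$ is nonincreasing. Let $\rho<\rho'$. Let $\eta'$ and $\zeta$ be independent Bernoulli configurations of densities $\rho'$ and $\rho/\rho'$, so that the product $\eta=\eta'\zeta$ has density $\rho$. Given a local $f$, set $g(\eta')=\E\{f(\eta)\,|\,\eta'\}$. The law of $\zeta$ is invariant under permutations of the sites. So $\nabla_{xy}g$ and $\nabla_zg$ are the conditional expectations of $(\nabla_{xy}f)(\eta)$ and $(\nabla_zf)(\eta)$. Also $1-\eta'_z\leq1-\eta_z$. By Jensen's inequality, the functional in \eqref{eq:var} at $(\rho',g)$ is at most its value at $(\rho,f)$. Hence $D(\rho')\leq D(\rho)$.
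\end{proof}

\subsection{The white noise limit and the tail}

\begin{proof}[Proof of Theorem~\ref{t:fluct}]
Let $Y_t=-\beta\sum_x\nabla q_t(x)(\eta_x-\rho)$. Since $\nabla q_t(0)=0$, Poisson's summation formula gives
\[
a_kY_t=\sum_{k'\in k+2\pi\Z^d}i\beta k'e^{-tk'\cdot\bar Dk'}.
\]
The sum of the terms with $k'\neq k$ is exponentially small in $t$, uniformly on $\T^d$. By \eqref{eq:conb} and Proposition~\ref{p:beta}, $\|a_k(P_tb-Y_t)\|_*=o(t^{-\alpha})$. The function $P_tb-Y_t$ has mean zero, so \eqref{eq:ES} gives the expansion in (i). Moreover
\[
\eps^{-\frac d2-1}Y_{t/\eps^2}=-\eps^{\frac d2}\beta\sum_x(\nabla q_t)(\eps x)(\eta_x-\rho).
\]
By Lindeberg's theorem, this converges in finite dimensional distributions to
\[
-\sqrt\chi\,\beta\int_{\R^d}\nabla q_t(x)\W(dx)=\beta\nabla u(t,0).
\]

Part (ii) follows in the same way from \eqref{eq:conf}, after subtracting a constant from $f$. The missing site $x=0$ contributes $q_t(0)=O(t^{-d/2})$ to the summation formula, which is negligible.
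\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main} and Corollary~\ref{c:msd}]
By \eqref{eq:C} and Theorem~\ref{t:fluct}(i),
\begin{align*}
C(t)&=\E\{Y_{t/2}\otimes Y_{t/2}\}+o(t^{-\frac d2-1})\\
&=\chi\,\beta\Big(\int_{\R^d}k\otimes k\,e^{-tk\cdot\bar Dk}\frac{dk}{(2\pi)^d}\Big)\beta+o(t^{-\frac d2-1}).
\end{align*}
The Gaussian integral equals $(2t)^{-1}(4\pi t)^{-d/2}(\det\bar D)^{-1/2}\bar D^{-1}$, which gives \eqref{eq:main}. The bound on $\beta$ was proved in Proposition~\ref{p:beta}. Finally, by \eqref{eq:msd} and \eqref{eq:GK},
\[
\E\{X_t\otimes X_t\}-2Dt=2\int_0^\infty\min(s,t)C(s)ds.
\]
For $d\geq3$ the right side equals $K_0-2\int_t^\infty(s-t)C(s)ds$. The corollary follows on inserting $C(s)=(K+o(1))s^{-d/2-1}$.
\end{proof}

\subsection{A comparison with solvable cases}
\label{s:solv}

Let $p(z)=1$ for $|z|=1$, and $p(z)=0$ otherwise. All matrices are then scalar, and \eqref{eq:main} reads
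\begin{equation}
Z(t)\sim-2\pi\rho(1-\rho)\Big(\frac{1-D}\rho-D'\Big)^2\big(4\pi(1+D)t\big)^{-\frac d2-1}.
\label{eq:nn}
\end{equation}

For $d=1$ our proof does not apply, since Lemma~\ref{lem:shift} fails. In this case $D=0$, and $\E\{X_t^2\}\sim2\frac{1-\rho}\rho\sqrt{t/\pi}$ by \cite{Ar}. As $C$ is nonnegative and nonincreasing, the monotone density theorem allows us to differentiate twice. This gives $Z(t)\sim-\frac{1-\rho}{4\sqrt\pi\rho}t^{-3/2}$, which is \eqref{eq:nn}. So \eqref{eq:main} also holds without assumption (ii).

For $d=2$ there is a formal check as $\rho\to1$. To first order in $1-\rho$, one may keep a single vacancy, as in \cite{BH}. On functions that are odd in $x_1$, the generator of its relative position is $\Delta-\frac12h\otimes h$, with $h=\delta_{e_1}-\delta_{-e_1}$. Let $g=(h,(-\Delta)^{-1}h)_{\ell^2}=2-4/\pi$. The formula for a rank one perturbation gives
\[
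D\approx(1-\rho)\frac{1-g/2}{1+g/2}=\frac{1-\rho}{\pi-1},
\]
so the square in \eqref{eq:nn} is close to $\pi^2/(\pi-1)^2$. The same formula gives the tail directly, with $4(1+g/2)^{-2}$ in place of that square. The two numbers are equal.

\appendix

\section{Technical lemmas}
\label{s:lem}

\begin{lem}[Regularity]
The operators $L$, $H_k$ and $a_k$ are continuous on $\cS$. If $f$ is local, then $t\mapsto P_tf$ is continuously differentiable in $\cS$, the function $P_tf$ is continuous on $\Omega$, and $\sum_x\|\partial_xP_tf\|_\infty<\infty$.
\label{lem:reg}
\end{lem}

\begin{proof}
Write $\ell(A)=1+\sum_{x\in A}|x|$, so that $|A|\leq\ell(A)$. By the Cauchy--Schwarz inequality,
\[
\sum_x\|\ell^m\partial_xf\|\les\Big(\sum_x|x|^{d+1}\|\ell^m\partial_xf\|^2\Big)^{1/2}\les\|\ell^{m+d+1}f\|,
\]
so $a_k$ is continuous. Since $\ell(\theta_zA)+\ell(A\cup\{z\})\les\ell(A)$, the operators $L_1$ and $H_k+L_0$ are bounded for each norm $\|\ell^m\cdot\|$. On the coefficients $\hat f$, the operator $L_0$ acts as the generator of the exclusion process $A_t$ with finitely many particles on $\Z^d_*$. This process jumps at rate $O(|A|)$, and a jump changes $\ell$ by $O(1)$. Hence $L_0$ is continuous on $\cS$, and by Gronwall's inequality $\E_A\{\ell(A_t)^{2m}\}\leq e^{C_mt}\ell(A)^{2m}$. The transition probabilities of $A_t$ are symmetric, so Jensen's inequality gives
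\[
\|\ell^me^{tL_0}f\|^2\leq e^{C_mt}\|\ell^mf\|^2.
\]

The Dyson series for $P_t$, with $L_1$ as the perturbation, thus converges in each of these norms, locally uniformly in $t$. The same applies to the time derivatives $P_tLf$ and $P_tL^2f$, because $Lf$ and $L^2f$ are local. Taylor's formula gives the differentiability in $\cS$.

Finally, consider the norm $\|f\|_\infty+\sum_x\|\partial_xf\|_\infty$ on continuous functions. By the stirring construction, $e^{tL_0}$ is an average over permutations of the sites, so it is a contraction for this norm. The operator $L_1$ is bounded for it. The Dyson series therefore converges in this norm as well.
\end{proof}

The next estimate is of the type used in \cite{LOV}. It is the only place where assumption (ii) enters.

\begin{lem}[Shifts and exchanges]
For $f\in L^2$, $\|\nabla_zf\|^2\les\cE_0(N^{1/2}f)$.
\label{lem:shift}
\end{lem}

\begin{proof}
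It suffices to consider $f$ of degree $n$. Write $\theta=\theta_{-z}$, so that
\[
\|\nabla_zf\|^2=\sum_{|A|=n}|\hat f(\theta A)-\hat f(A)|^2.
\]
Order $\Z^d_*$ by the value of $z\cdot x$, breaking ties lexicographically. Then $\theta x<x$ for all $x$. We pass from $A$ to $\theta A$ by moving the points $x\in A$ to $\theta x$, one at a time and in increasing order. Just before $x$ moves, the set is
\[
B=\theta\big(A\cap\{y<x\}\big)\cup\big(A\cap\{y\geq x\}\big).
\]
It does not contain $\theta x$, so the move is the exchange of the sites $x$ and $\theta x$. The pair $(B,x)$ determines $A$, since the first set in the union is $B\cap\{y<x\}$. By the Cauchy--Schwarz inequality over the $n$ moves,
\[
\|\nabla_zf\|^2\leq n\sum_{x\in\Z^d_*}\|\nabla_{x,\theta x}f\|^2.
\]

For $x\neq z$, the pair $\{x,\theta x\}$ is a bond of rate $p(z)$. The remaining pair is $\{z,-z\}$. Choose $z'\neq\pm z$ in the support of $p$. Then $z,\ z+z',\ z',\ z'-z,\ -z$ is a path of bonds in $\Z^d_*$. So $\pi_{z,-z}$ is a product of at most seven exchanges along bonds, and $\|\nabla_{z,-z}f\|^2\les\cE_0(f)$.
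\end{proof}

\begin{lem}[Trace estimates]
For $f\in\cS$,
\[
\|\Lambda\partial_zf\|^2+\sum_{\{x,y\}}p(x-y)\|\partial_x\partial_yf\|^2\les\|Nf\|\,\cE_0(Nf)^{1/2}=[f]_2^2.
\]
\label{lem:trace}
\end{lem}

\begin{proof}
A real square summable sequence $(u_n)_{n\geq1}$ satisfies
\begin{equation}
u_1^2=\sum_{n\geq1}(u_n^2-u_{n+1}^2)\leq2\Big(\sum_nu_n^2\Big)^{1/2}\Big(\sum_n(u_{n+1}-u_n)^2\Big)^{1/2}.
\label{eq:agmon}
\end{equation}
Also, since $\partial_y\nabla_{yy'}g=(\partial_{y'}g)\circ\pi_{yy'}-\partial_yg$,
\begin{equation}
\big|\|\partial_{y'}g\|-\|\partial_yg\|\big|\leq\|\partial_y\nabla_{yy'}g\|\leq\chi^{-1/2}\|\nabla_{yy'}g\|.
\label{eq:dia}
\end{equation}
With $u_n=\|\partial_{nz}g\|$, these give $\|\partial_zg\|^2\les\|N^{1/2}g\|\cE_0(g)^{1/2}$. We take $g=N^{1/2}f$, for which $\partial_zg=\Lambda\partial_zf$. This bounds the first term.

Every bond can be written as $\{x,x+z\}$ in such a way that the ray $\{x+nz:n\geq0\}$ avoids the origin. For such $(x,z)$, apply \eqref{eq:agmon} to $u_n=\|\partial_{x+nz}\partial_xf\|$, and apply \eqref{eq:dia} to $g=\partial_xf$. The exchanges that occur do not involve $x$, so they commute with $\partial_x$. Summing over $(x,z)$ and using the Cauchy--Schwarz inequality, we bound the second term by a constant times
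\[
\Big(\sum_{x,y}\|\partial_y\partial_xf\|^2\Big)^{1/2}\Big(\sum_{\{y,y'\}}p(y-y')\sum_x\|\partial_x\nabla_{yy'}f\|^2\Big)^{1/2}\les\|Nf\|\,\cE_0(N^{1/2}f)^{1/2}.
\]
Since $\cE_0(N^{1/2}f)\leq\cE_0(Nf)$, the lemma follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AW} B.~J. Alder and T.~E. Wainwright, \emph{Decay of the velocity autocorrelation function}, Phys. Rev. A 1 (1970), 18--21.

\bibitem{Ar} R. Arratia, \emph{The motion of a tagged particle in the simple symmetric exclusion system on $\Z$}, Ann. Probab. 11 (1983), 362--373.

\bibitem{vB} H. van Beijeren, \emph{Mode coupling theory for purely diffusive systems}, J. Stat. Phys. 35 (1984), 399--412.

\bibitem{vBK} H. van Beijeren and R. Kutner, \emph{Mean square displacement of a tracer particle in a hard-core lattice gas}, Phys. Rev. Lett. 55 (1985), 238--241.

\bibitem{BH} M.~J.~A.~M. Brummelhuis and H.~J. Hilhorst, \emph{Tracer particle motion in a two-dimensional lattice gas with low vacancy density}, Physica A 156 (1989), 575--598.

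\bibitem{DFGW} A. De Masi, P.~A. Ferrari, S. Goldstein and W.~D. Wick, \emph{An invariance principle for reversible Markov processes. Applications to random motions in random environments}, J. Stat. Phys. 55 (1989), 787--855.

\bibitem{EMDB} M.~H. Ernst, J. Machta, J.~R. Dorfman and H. van Beijeren, \emph{Long time tails in stationary random media. I. Theory}, J. Stat. Phys. 34 (1984), 477--495.

\bibitem{Fr} J. Fr\"ohlich, \emph{On the infrared problem in a model of scalar electrons and massless, scalar bosons}, Ann. Inst. H. Poincar\'e Sect. A 19 (1973), 1--103.

\bibitem{GGM} A. Giunti, Y. Gu and J.-C. Mourrat, \emph{Heat kernel upper bounds for interacting particle systems}, Ann. Probab. 47 (2019), 1056--1095.

\bibitem{GNO} A. Gloria, S. Neukamm and F. Otto, \emph{Quantification of ergodicity in stochastic homogenization: optimal bounds via spectral gap on Glauber dynamics}, Invent. Math. 199 (2015), 455--515.

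\bibitem{GY} C. Gu and L. Yang, \emph{Relaxation to equilibrium of conservative dynamics II: non-gradient exclusion processes}, preprint, 2025.

\bibitem{GYZ} C. Gu, L. Yang and L. Zhao, \emph{Scaling limit of additive functionals for reversible non-gradient exclusion process: critical cases}, arXiv:2606.13442.

\bibitem{Gu} Y. Gu, \emph{A central limit theorem for fluctuations in one dimensional stochastic homogenization}, arXiv preprint, August 2015.

\bibitem{JLQY} E. Janvresse, C. Landim, J. Quastel and H.-T. Yau, \emph{Relaxation to equilibrium of conservative dynamics. I: Zero-range processes}, Ann. Probab. 27 (1999), 325--360.

\bibitem{KV} C. Kipnis and S.~R.~S. Varadhan, \emph{Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions}, Comm. Math. Phys. 104 (1986), 1--19.

\bibitem{KLO} T. Komorowski, C. Landim and S. Olla, \emph{Fluctuations in Markov processes: time symmetry and martingale approximation}, Springer, 2012.

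\bibitem{LOV} C. Landim, S. Olla and S.~R.~S. Varadhan, \emph{Symmetric simple exclusion process: regularity of the self-diffusion coefficient}, Comm. Math. Phys. 224 (2001), 307--321.

\bibitem{LY} C. Landim and H.-T. Yau, \emph{Fluctuation-dissipation equation of asymmetric simple exclusion processes}, Probab. Theory Related Fields 108 (1997), 321--356.

\bibitem{Mo} J.-C. Mourrat, \emph{Variance decay for functionals of the environment viewed by the particle}, Ann. Inst. H. Poincar\'e Probab. Statist. 47 (2011), 294--327.

\bibitem{Qu} J. Quastel, \emph{Diffusion of color in the simple exclusion process}, Comm. Pure Appl. Math. 45 (1992), 623--679.

\bibitem{Re} F. Rezakhanlou, \emph{Propagation of chaos for symmetric simple exclusions}, Comm. Pure Appl. Math. 47 (1994), 943--957.

\end{thebibliography}

\end{document}
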